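\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}

\title[Global rigidity of Anosov actions on closed manifolds]
{Global Rigidity of Volume Preserving Higher Rank Anosov Actions on Closed Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
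We show that a volume preserving $\Z^k$-action with one Anosov element on an arbitrary closed manifold is $C^\infty$-conjugate to an affine action on an infranilmanifold, unless it has a dense family of rank one subsystems.
\end{abstract}

\maketitle

\section{Introduction}

A smooth action $\alpha$ of $\Z^k$ on a closed manifold $M$ is \emph{Anosov} if one of its elements is an Anosov diffeomorphism. The standard examples are affine actions on infranilmanifolds. Others are built from single nonlinear Anosov diffeomorphisms, for instance by taking products. Katok and Spatzier conjectured that such rank one constructions are the only source of nonlinearity: an irreducible Anosov action with $k\ge2$ should be smoothly conjugate to an affine one.

Suppose $M$ is known to be an infranilmanifold. Fisher, Kalinin and Spatzier \cite{FKS} proved the conjecture when a $\Z^2$ subgroup has ergodic linearization and every Weyl chamber contains an Anosov element. Rodriguez Hertz and Wang \cite{RW} removed the second assumption. Both proofs raise the regularity of the Franks--Manning conjugacy. On a general manifold no such conjugacy is available, and the conjecture has remained open \cite{DZ}. Here we treat arbitrary manifolds, for actions that preserve a volume.

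Without a linear model, irreducibility has to be expressed in terms of $\alpha$ itself. A point $q$ is \emph{periodic} if its stabilizer has finite index in $\Z^k$. We call a periodic point $q$ a \emph{rank one point} if some subgroup of rank $k-1$ of its stabilizer fixes a nonzero vector of $T_qM$.

\begin{theorem}\label{main}
Let $\alpha$ be a $C^\infty$ Anosov action of $\Z^k$, $k\geq2$, on a closed connected manifold $M$, preserving a smooth volume. Suppose that the rank one points are not dense in $M$. Then $\alpha$ is $C^\infty$-conjugate to an affine action on an infranilmanifold.
\end{theorem}

For a product of two Anosov diffeomorphisms every periodic point has rank one. In general a rank one point lies on a curve that is fixed pointwise by a subgroup of rank $k-1$ (Lemma \ref{curve}). The fixed set of this subgroup is a \emph{rank one subsystem}, that is, an infinite closed invariant set on which $\Z^k$ acts through a virtually cyclic group. So a non-affine action has a dense family of rank one subsystems. This gives two simple criteria.

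\begin{corollary}\label{finite}
Let $\alpha$ be a volume preserving $C^\infty$ Anosov action of $\Z^k$ on a closed connected manifold. Suppose that each nonzero element of some $\Z^2$ subgroup has only finitely many fixed points. Then $\alpha$ is $C^\infty$-conjugate to an affine action on an infranilmanifold.
\end{corollary}

\begin{corollary}\label{berend}
The same conclusion holds for a faithful volume preserving $C^\infty$ Anosov action of $\Z^k$, $k\ge2$, whose proper closed invariant subsets are all totally disconnected.
\end{corollary}

On a torus, the condition on fixed points in Corollary \ref{finite} says that no nonzero element of $\Z^2$ has a root of unity as an eigenvalue. This is exactly the ergodicity assumption of \cite{FKS}. Corollary \ref{berend} is a converse to Berend's theorem \cite{Be} on closed invariant sets of irreducible toral actions.

The earlier classification results on general manifolds restrict the derivative cocycle. Kalinin and Spatzier \cite{KSp} and Spatzier and Vinhage \cite{SV} treat actions with many Anosov elements and one-dimensional coarse Lyapunov foliations. Katok and Rodriguez Hertz \cite{KR} treat actions of maximal rank. Kalinin and Sadovskaya \cite{KSa1}, Damjanovi\'c and Xu \cite{DX}, and Damjanovi\'c, Spatzier, Vinhage and Xu \cite{DSVX} allow foliations of higher dimension. They assume many Anosov elements together with conformality, pinching or non-resonance conditions. We need one Anosov element, and we allow arbitrary multiplicities, resonances and Jordan blocks. For lattices in higher rank simple Lie groups, where cocycle superrigidity controls the derivative, volume preserving Anosov actions were recently classified by Lee and Maldonado \cite{LM}.

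Theorem \ref{main} is deduced from a regularity theorem. By an \emph{equivariant bundle} we mean a smooth vector bundle over $M$ with a smooth linear lift of $\alpha$.

\begin{theorem}\label{regular}
Under the assumptions of Theorem \ref{main}, every measurable invariant section of an equivariant bundle agrees almost everywhere with a $C^\infty$ section.
\end{theorem}

In particular the Oseledets splitting is smooth. This yields a smooth invariant connection, and we finish with the theorem of Benoist and Labourie \cite{BL}, as was done in \cite{GS,KSa1,DX}.

The proof of Theorem \ref{regular} has two stages. The first concerns continuous sections. At a periodic point that is not of rank one, the stabilizer acts non-discretely on every minimal invariant subspace. An invariant section then satisfies a differential equation along this subspace. We carry the equation to typical points by the closing lemma. One consequence is that the Anosov splitting is smooth.

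A measurable section cannot be restricted to such a subspace, so the second stage works with typical points. Following Katok and Spatzier \cite{KS}, we use returns of a Lyapunov hyperplane to produce isometries that preserve the section. As in \cite{KKR}, the hyperplane must first be synchronized by a time change. Most of the work lies in proving the necessary ergodicity of the synchronized hyperplane. We show that its ergodic components always meet the unstable leaves in the level sets of polynomials (Theorem \ref{fibers}). If these level sets are proper, entropy arguments show that they fit together into a smooth foliation with compact leaves, and this forces every periodic point to have rank one. The comparisons of nearby leaves in this stage owe much to the drift arguments of \cite{Ra,BQ,EM}. The idea of studying invariant sections through their coefficients in normal forms appears in the templates of \cite{TZ}.

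Section \ref{prelim} develops normal forms. Section \ref{periodic} treats continuous sections. Sections \ref{components} and \ref{factors} study the synchronized hyperplanes, and Section \ref{proof} completes the proofs. A criterion for smoothness that is used twice is proved independently in Section \ref{uniform}.

\emph{What remains open.} Theorem \ref{main} falls short of the full conjecture in two respects. It assumes an invariant volume. It also excludes rank one subsystems, whereas the conjecture is usually stated with rank one factors. For affine actions on tori the two conditions agree. On nilmanifolds ours is stronger, since the center may carry a rank one subsystem even when there is no rank one factor.

\begin{question}
Does a transitive Anosov $\Z^k$-action without rank one points preserve a smooth volume?
\end{question}

\section{Preliminaries}\label{prelim}

\subsection{Conventions}
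Smooth means $C^\infty$. We write $b$ for $\alpha(b)$ and fix an Anosov element $f$. We use an adapted metric, scaled so that unit balls in the leaves are small discs. The normalized volume $\mu$ is ergodic for $f$. Until the last step of the proof, connectedness of $M$ is used only through this ergodicity. The Oseledets bundle of $f$ with exponent $\lambda$ is denoted by $E_\lambda$. Each statement about unstable leaves has a stable counterpart, obtained by replacing $f$ with $f^{-1}$.

We discard null sets freely, using absolute continuity of the stable and unstable foliations. A \emph{Lusin set} is a compact set of measure close to one on which the measurable objects under discussion are continuous and the almost everywhere limits under discussion are uniform. Spaces of measurable maps carry the topology of local convergence in measure.

A measurable vector bundle with a linear lift of $f$ is \emph{pure} of exponent $\chi$ if $\|f^n\|\le e^{\chi n+o(|n|)}$ as $n\to\pm\infty$ along the returns to some set of positive measure. This does not depend on the measurable norm. Summing $e^{-\chi n-\e|n|}\|f^nv\|$ over these returns gives a \emph{Lyapunov norm}, which $f$ multiplies by a factor between $e^{\chi-\e}$ and $e^{\chi+\e}$. Oseledets bundles are pure. So are duals, tensor products and invariant subquotients of pure bundles.

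\subsection{Normal forms}
We need a version for sections of the non-stationary normal forms of \cite{GK,KSa2,Me}; see also \cite{BEFR}. Let $B$ be an equivariant bundle. Write $\|s\|_{r,x}$ for the $C^r$ norm of a section on the unit ball of $W^u(x)$. Let $\cP^{\le\kappa}_x(B)$ be the space of smooth sections $s$ over $W^u(x)$ such that
\[
\limsup_{n\to\infty}\tfrac1n\log\|f^{-n}_*s\|_{r,f^{-n}x}\le\kappa\quad\text{for all }r .
\]
This space depends only on the leaf, and the family of these spaces is $\Z^k$-invariant. We omit $B$ in the case of functions.

\begin{lemma}\label{normal}
Let $N$ be large in terms of $\kappa$. For every $x$, the $N$-jet along $W^u$ maps $\cP_x^{\le\kappa}(B)$ isomorphically onto the space of $N$-jets at $x$ whose backward exponential growth rate is at most $\kappa$.
\end{lemma}

\begin{proof}
Taylor's formula and the chain rule give $C_0,\lambda_0>0$ with the following property. If $s$ has zero $N$-jet at $f^{-n}x$ and $r>N$, then
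\begin{equation}\label{flat}
\|f^n_*s\|_{r,x}\le C_r\,e^{(C_0-\lambda_0N)n}\|s\|_{r,f^{-n}x}.
\end{equation}
The same holds, with another constant, on any compact part of $W^u(x)$. Take $\lambda_0N>C_0+\kappa$. Then injectivity is immediate. Given a jet $v$ of growth rate at most $\kappa$, let $s_n$ be the Taylor polynomial of $f_*^{-n}v$ in a chart at $f^{-n}x$. The difference $f_*s_{n+1}-s_n$ has zero $N$-jet. By \eqref{flat}, $f^n_*s_n$ converges in $C^\infty$ on compact sets to a section with jet $v$ and with the required growth.
\end{proof}

Let $x$ be typical or periodic. Each jet space at $x$ is the sum of its Oseledets spaces, and we give \emph{weight} $\kappa$ to the one with exponent $-\kappa$. This defines a grading $\cP_x(B)=\bigoplus\cP^\kappa_x(B)$ of the union of the spaces $\cP_x^{\le\kappa}(B)$. Weights add under multiplication. Choose homogeneous functions $u_i$ whose differentials form a basis of $(E^u_x)^*$, and homogeneous sections $e_j$ whose values form a basis of $B_x$. The monomials $u^\beta e_j$ give bases of all jet spaces, so they form a basis of $\cP_x(B)$. Near $x$ the $u_i$ are coordinates and the $e_j$ are a frame. Pushing forward from backward returns to a Lusin set, or along the periodic orbit, shows that this holds on the whole leaf $W^u(x)\cong\R^d$. We speak of \emph{homogeneous coordinates} at $x$, and call the elements of $\cP_x(B)$ \emph{polynomials}.

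A polynomial automorphism is \emph{graded} if it preserves weights, and \emph{filtered} if it does not increase them. A polynomial map that does not increase weights and has invertible derivative at one point is a filtered automorphism, since it acts injectively on each $\cP^{\le\kappa}$. In homogeneous coordinates the elements of $\Z^k$ are graded, and a change of base point in the leaf is filtered. Along returns to a Lusin set, $f^n$ is the dilation by $e^{\kappa n}$ in weight $\kappa$, composed with a graded map which, like its inverse, has coefficients at most $e^{o(|n|)}$.

\begin{lemma}\label{curve}
If a subgroup $H$ of the stabilizer of a periodic point $q$ fixes a nonzero vector of $T_qM$, then it fixes pointwise a curve through $q$.
\end{lemma}

\begin{proof}
We may take the vector in $E^u_q$. Let $\lambda$ be the largest exponent at $q$ for which $H$ fixes a nonzero vector of $E_\lambda(q)$. Each $\cP^\kappa_q$ is the sum of the largest subspace on which $H$ is unipotent and of its invariant complement. Choose the $u_i$ in these summands. Let $L$ be the common zero set of the complements and of all $\cP_q^\kappa$ with $0<\kappa<\lambda$. It is $H$-invariant, and it is the coordinate subspace of the unipotent coordinates of weight $\lambda$. The action of $H$ on $L$ is linear and unipotent, so it fixes a line pointwise.
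\end{proof}

\subsection{Holonomies and layers}\label{layers}
The pure bundle $\cP^\kappa(B)\cong\cP^{\le\kappa}(B)/\cP^{<\kappa}(B)$ has the same fiber at all typical points of an unstable leaf. We call this identification the \emph{holonomy}, and call an object \emph{parallel} if the holonomy preserves it. The holonomy commutes with $\Z^k$.

\begin{lemma}\label{IP}
Let $V$ be obtained from the bundles $\cP^\kappa(B)$ by taking duals, tensor products and $f$-invariant subquotients. Every $f$-invariant measurable family of probability measures on $\mathbb P(V)$ is parallel. In particular:
\begin{enumerate}
\item invariant subbundles, conformal structures and finite sets of flags are parallel;
\item an invariant family of nonempty closed subsets of a Grassmannian of $V$ contains a parallel family of nonempty subsets.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Ledrappier's theorem \cite{Le}, see also \cite{AV}. Let $T$ be an invertible measure preserving map, and let $\fB\supset T^{-1}\fB$ be a $\sigma$-algebra whose iterates generate. Let $A$ be a $\fB$-measurable linear cocycle with $\log\|A^{\pm1}\|$ integrable and with a single Lyapunov exponent. The theorem says that every invariant family of probability measures on projective space is $\fB$-measurable.

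Take $T=f^{-1}$, and let $\fB$ be generated by the unstable plaques of a Markov partition. Norm $\cP^{\le\kappa}(B)$ by the supremum over the unit neighborhood of the plaque, and give its parallel subquotients the induced norms. Then $f$ has bounded norm. Its $\log|\det|$ is bounded above and, by purity, has a finite average, so it is integrable. Hence the logarithm of the norm of the inverse is integrable too. The theorem gives constancy on plaques, and so on leaves. Applied to exterior powers, it shows that invariant subbundles are parallel, so that we may pass to subquotients and repeat. The objects in (1) determine and are determined by measures on projective spaces. For (2), take the supports of an invariant family of measures on the given sets.
\end{proof}

For $\lambda>0$ the bundle $E_\lambda^*$ is a quotient of $\cP^\lambda$, and we give $E_\lambda$ the resulting unstable holonomy. It also has a stable holonomy, as a quotient of a space of homogeneous sections of $TM$ over stable leaves.

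Consider the sum of all $E_{\lambda'}$ with $\lambda'>\lambda>0$ and of an $f$-invariant subbundle of $E_\lambda$. Take the polynomials of weight less than $\lambda$, together with those of weight $\lambda$ whose differentials annihilate this sum. By Lemma \ref{IP} their span depends only on the leaf. Their common level sets form a \emph{fast foliation} $F$. In suitable homogeneous coordinates $F(x)$ is a coordinate subspace, and we use the terminology above for restrictions to it. If $F'\subset F$ are fast foliations defined with the same $\lambda$, then $F(x)/F'$ is an affine space modeled on a subquotient of $E_\lambda$.

Since $\Z^k$ is amenable, the algebraic hull of its cocycle on each $E_\lambda$ is amenable \cite[Chapter 9]{Z}. A finite index subgroup of the hull therefore preserves a flag and a conformal structure on each successive quotient. The flag has a finite orbit under the hull. Choosing one such flag for each $\lambda$ defines a finite measurable extension $\Omega\to M$. By Lemma \ref{IP}, stable and unstable leaves lift to $\Omega$. We replace $\Omega$ by an ergodic component of $f$ and $\Z^k$ by its stabilizer. Passing to this finite index subgroup does not change the set of rank one points. The results of this section hold over $\Omega$ with the same proofs. Over $\Omega$ we obtain $\Z^k$-invariant fast foliations
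\[
F_0\subset F_1\subset\dots\subset F_\ell=W^u ,
\]
where the leaves of $F_0$ are points. Each \emph{layer} $F_l/F_{l-1}$ is an affine space with an invariant parallel conformal structure.

\subsection{Invariant objects that are smooth along leaves}

\begin{lemma}\label{poly}
Let $F$ be a fast foliation.
\begin{enumerate}
\item An $f$-invariant measurable section of $B$ that is smooth along almost every leaf of $F$ agrees on $F(x)$ with an element of $\cP^0_x(B)$.
\item Let $D\subset TF$ be an $f$-invariant measurable subbundle. Suppose that on a neighborhood of almost every $x$ in $F(x)$, it agrees almost everywhere with the tangent bundle of a smooth foliation. Then there are homogeneous coordinates $(p,y)$ on $F(x)$ with $D=\ker dp$ almost everywhere on $F(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The $N$-jet of the section along $F$ is an invariant vector, so it has weight zero by recurrence. Subtract the polynomial with this jet. The difference is equivariant and has zero $N$-jet. Its $C^{N+1}$ norm is bounded along backward returns to a Lusin set, so it vanishes by the estimate \eqref{flat} on $F$.

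(2) The $N$-jets of local first integrals form an invariant, hence graded, subspace. Choose homogeneous $p_i$ with jets in this subspace whose differentials form a basis of the annihilator of $D_x$. At a backward return to a Lusin set, $p_i\circ f^n$ has size at most $e^{Cn}$, with $C$ independent of $N$. Its derivative along $D$ at distance $\rho$ from $f^{-n}x$ is then $O(e^{Cn}\rho^N)$. Compact subsets of $F(x)$ correspond to $\rho=O(e^{-\lambda_0n})$. For large $N$ we get $dp_i|_D=0$.
\end{proof}

Let $F'\subset F$ be fast foliations defined with the same $\lambda$. Let $(z,y)$ be homogeneous coordinates on $F(x)$, with $z$ a coordinate on $F(x)/F'$. Suppose that an invariant section $\sigma$ is smooth along $F'$. By Lemma \ref{poly},
\[
\sigma(z,y)=\sum\nolimits_I\tau_I(z)\,m_I(y),
\]
where $m_I$ runs over the monomial sections $y^\beta e_j$ of weight $-\kappa_I\le0$. Put
\begin{equation}\label{template}
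\cT_x=\operatorname{span}\{z^\gamma\tau_I(z):\ \lambda|\gamma|+\kappa_I\le\max\nolimits_J\kappa_J\}.
\end{equation}
A filtered change of coordinates and frame replaces $\tau_J$ by a combination of the $z^\gamma\tau_I$ with $\lambda|\gamma|+\kappa_I\le\kappa_J$. So $\cT_x$ is a finite-dimensional space of functions on $F(x)/F'$ that depends neither on the coordinates nor on the base point. It is equivariant under every element that preserves $\sigma$, $F$ and $F'$.

\section{Periodic points and continuous sections}\label{periodic}

In this section we prove the following.

\begin{proposition}\label{continuous}
Suppose that the rank one points are not dense. Then every continuous invariant section of an equivariant bundle is smooth. In particular $E^s$ and $E^u$ are smooth.
\end{proposition}

The last assertion follows by considering the projection onto $E^s$ along $E^u$. We begin by approximating normal forms at periodic points, in the spirit of \cite{K}. A \emph{chart} on an unstable leaf is a system of global coordinates together with a frame of $B$. The word ``filtered'' always refers to the weights at typical points.

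\begin{lemma}\label{closing}
For almost every $x$ there are periodic points $q\to x$ and charts on $W^u(q)$, centered at $q$, with the following properties.
\begin{enumerate}
\item They converge, in $C^\infty$ on compact sets, to a given homogeneous chart at $x$.
\item The stabilizer of $q$ acts in the chart at $q$ by filtered maps.
\item The chart at $q$ is a limit of charts on leaves $f^jW^u(x)$ that differ from homogeneous charts by filtered maps.
\end{enumerate}
\end{lemma}

\begin{proof}
Only the finitely many weights $\kappa$ up to the largest weight of a $u_i$ or an $e_j$ will matter. Let $\delta$ be less than half of every gap between consecutive weights in this range and the next one, and let $\e\ll\delta$. On jets of a fixed high order, the splitting into weights $\le\kappa$ and $>\kappa$ is a uniform exponential dichotomy in Pesin's Lyapunov norms. These norms are comparable to the Riemannian ones up to a factor that changes by at most $e^\e$ at each step.

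Let $x$ and $f^nx$ be close points of a Lusin set. The closing lemma gives $q=f^nq$ with
\[
d(f^jx,f^jq)\le C\,d(x,f^nx)\,e^{-\lambda_0\min(j,n-j)},\qquad 0\le j\le n .
\]
The point $q$ is periodic for $\alpha$, since $f^n$ has finitely many fixed points. Let $x_0$ be the intersection of $W^u_{\rm loc}(x)$ and $W^s_{\rm loc}(q)$, and put $x_m=f^{mn}x_0$. The backward orbit of $x_m$ shadows the orbit segment of $x$ repeated $m$ times, and then the past of $x$, with estimates of the same form. The jet cocycles are H\"older. For small $\e$, along the backward orbits of $q$ and $x_m$ they are therefore uniformly small perturbations, in Lyapunov norms, of the cocycles along these pseudo-orbits.

Exponential dichotomies persist under such perturbations. Hence the spaces $\cP^{\le\kappa+\delta}$ and $\cP^{\le\kappa+\delta}(B)$ at $q$ and at $x_m$ have the same dimensions as at $x$. Their elements grow at rate at most $\kappa+O(\e)$, with uniform constants. The spaces at $x_m$ tend to those at $q$ as $m\to\infty$, and the latter tend to those at $x$ as $f^nx\to x$. By the proof of Lemma \ref{normal} the convergence is in $C^\infty$ on compact sets.

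Approximate $u_i$ and $e_j$ in these spaces, first at $q$ and then at $x_m$. The resulting monomials of weight at most $\kappa$ are independent and lie in the space of level $\kappa+\delta$, so they span it. In particular they span the homogeneous generators, so we do obtain charts. Since these spaces depend only on the leaf and are $\Z^k$-invariant, (2) and (3) follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{continuous}]
Let $\sigma$ be the section. By symmetry and Proposition \ref{boot}, it suffices to show that $\sigma$ is smooth along almost every unstable leaf. We go through the positive exponents in decreasing order. Let $F$ be the fast foliation tangent to $\bigoplus_{\lambda'\ge\lambda}E_{\lambda'}$, with coordinates $(z,y)$, $z\in E_\lambda$. Assume that $\sigma$ is polynomial in $y$.

There is a largest subspace $S_x\subset E_\lambda$ such that $\sigma$ is a polynomial of bounded degree on all translates of $S_x\times\{y\text{-space}\}$ in $F(x)$. It is an invariant subbundle, so it defines a fast foliation $F'\subset F$. By Lemma \ref{poly} and continuity, $\sigma$ has weight at most zero on every leaf of $F'$ in a typical unstable leaf. We suppose $V=E_\lambda/S\neq0$ and derive a contradiction. The space $\cT_x$ of \eqref{template} consists of continuous functions on $V_x$.

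Call a subspace $L\subset V_x$ \emph{good at $x$} if there are a nonzero $\zeta\in\operatorname{End}(L)$ and a nonzero polynomial $R$, of degree at most the number of generators in \eqref{template}, such that
\begin{equation}\label{ode}
R(d/dt)\,\tau(e^{t\zeta}w)=0\quad\text{for all }\tau\in\cT_x,\ w\in L
\end{equation}
in the sense of distributions. We can normalize $\zeta$ and $R$, so this condition survives limits of $L$ and locally uniform limits of the generators.

\textbf{Step 1}: \emph{Good subspaces exist.} By ergodicity we may take $x$ in an open set without rank one points. Apply Lemma \ref{closing}, and write $\sigma$ in the chart at $q$. By (3) there is a subspace $S_q$ of the $z$-space, with $\dim S_q=\dim S_x$, such that $\sigma$ has weight at most zero on the translates of $S_q\times\{y\text{-space}\}$. For $q$ near $x$ it is unique. Otherwise $\sigma$ would have bounded degree along the sum of two such subspaces, and by (1) this would contradict the maximality of $S_x$ in the limit. For the same reason $S_q\to S_x$.

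By (2) and uniqueness, the stabilizer of $q$ acts linearly on the quotient of the $z$-space by $S_q$. It preserves the space $\cT_q$ defined by \eqref{template}. Let $L$ be a minimal invariant subspace of this quotient. The stabilizer acts on $L$ through a subgroup of $\R^*$ or $\mathbb C^*$. If this subgroup were discrete, it would have rank at most one. A subgroup of rank $k-1$ would then act trivially on a subquotient of $T_qM$. Being abelian, it would fix a nonzero vector of $T_qM$, which is excluded. So the closure of the subgroup contains a one-parameter group $e^{t\zeta}$. This group preserves the finite-dimensional space of continuous functions $\cT_q|_L$, which gives \eqref{ode} at $q$. Now let $q\to x$.

\textbf{Step 2}: \emph{For almost every $x$ there is a regular smooth curve through $0\in V_x$ along which all functions in $\cT_x$ are smooth.} By Lemma \ref{IP}(2), one subspace $L$ is good at almost all points of a typical leaf $F(x)$. In almost every translate of $L$, choose a center $z_0$ at which $L$ is good, with endomorphism $\zeta$. Every point of the translate outside $z_0+\ker\zeta$ lies on a regular curve $z_0+e^{t\zeta}w$. Along this curve the functions in $\cT_x$ solve \eqref{ode}. Fubini's theorem gives the claim.

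\textbf{Step 3}: \emph{Straightening the curve.} Let $z(t)$ be such a curve, with $z(0)=0$. Choose $n\to\infty$ with $f^nx\to x$ in a Lusin set, and let $A_n$ be the action of $f^n$ on $V$. Put $\rho_n=|A_nz'(0)|^{-1}=e^{-\lambda n+o(n)}$. Since $\|A_n\|\rho_n^2\to0$, the curves $A_nz(\rho_nt)$ subconverge to a line through $0$. The generators of $\cT_{f^nx}$, pulled back by $A_n$, are combinations of the generators of $\cT_x$ with coefficients at most $e^{Cn}$. By Taylor's formula, along these curves they are within $O(e^{Cn}\rho_n^N)$ of polynomials in $t$ of degree less than $N$. Fix $N>C/\lambda$. In the limit, the functions in $\cT_x$ are polynomials of degree less than $N$ on a line through $0$.

The lines with this property form a closed invariant family. By Lemma \ref{IP}(2) one direction has the property at almost all points of $F(x)$, and by continuity at all points. This contradicts the maximality of $S_x$.
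\end{proof}

\section{Time changes and their ergodic components}\label{components}

The hypothesis on periodic points is not used in this section.

\subsection{Synchronized hyperplanes}
A measurable cocycle $\psi:\Z^k\times\Omega\to\R$ defines an action $b(x,t)=(bx,t+\psi(b,x))$ on $\Omega\times\R$. We call $\psi$ \emph{admissible} if two conditions hold. First, $\psi(f,\cdot)$ lies between two positive constants. Second, the stable and the unstable leaves lift measurably to $\Omega\times\R$ as graphs, in a way that is invariant under this action and under translation in $t$.

There are two examples. A smooth cocycle on $M$ with $\psi(f,\cdot)>0$ is admissible, the lifts being given by the usual convergent series. For the second, choose a Lyapunov norm in the conformal class of the layer $F_l/F_{l-1}$, and let $e^{\psi_l(b,x)}$ be the conformal factor of $b$. We regard $(x,t)$ as the norm $e^{-t}|\cdot|_x$ on the layer at $x$. The two holonomies then lift the leaves.

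Let $X=(\Omega\times\R)/\langle f\rangle$. It has finite measure and carries the ergodic flow $g_s(x,t)=(x,t-s)$. The group $\Z^k/\langle f\rangle$ acts on $X$ and commutes with the flow. It plays the role of a Lyapunov hyperplane after a time change. Let
\[
\pi:X\to Y
\]
be the map to the space of its ergodic components. We realize $Y$ as a compact metric space on which the induced flow is continuous. Leaves in $X$ are the lifted leaves, and they inherit the normal forms and the foliations $F_l$. Fix $g=g_{s_0}$, $s_0>0$, ergodic on $X$. The exponents of $g$ are a constant multiple of those of $f$, and in this section we rescale the weights accordingly.

Let $\varphi$ be a measurable map from $X$ to a separable metric space. For any two points $x,x'$ of a conull set that lie on the same unstable leaf,
\begin{equation}\label{asymp}
d\big(\varphi(g^{-n}x),\varphi(g^{-n}x')\big)\to0\quad\text{along a set of $n\to+\infty$ of density one.}
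\end{equation}
Indeed, after a measurable relabeling of the sheets of $\Omega$ and a measurable shift of $t$, the lifts of the Markov plaques are horizontal. The two orbits are then asymptotic in the ordinary sense, and \eqref{asymp} follows from the theorems of Lusin and Birkhoff.

\subsection{Ergodic components are polynomial along leaves}

\begin{theorem}\label{fibers}
Let $\psi$ be admissible. One can choose homogeneous coordinates $(p,y)$ on $W^u(x)$, measurably in $x\in X$, so that almost everywhere on the leaf
\[
\pi=\Pi_{\pi(x)}\circ p .
\]
Here $\Pi_{\pi(x)}:\R^e\to Y$ is injective off a null set and depends only on $\pi(x)$.
\end{theorem}

We denote by $Z^u$ the foliation by the level sets of $p$. By injectivity, the elements of $\Z^k$ preserve the coordinates $p$, and typical points of one leaf of $Z^u$ have the same coordinates $p$. The foliation is determined by $\pi$, so it is invariant under the flow and descends to $\Omega$.

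\begin{proof}
We prove the statement for $F_l$ in place of $W^u$, by induction on $l$. It is trivial for $l=0$. Assume it for $F'=F_{l-1}$, with foliation $Z$, and put $F=F_l$. Extend $(p,y)$ to homogeneous coordinates $(z,p,y)$ on $F(x)$, where $z$ is a conformal coordinate on the layer, of weight $\lambda$. Let $F'_z$ be the leaf of $F'$ with coordinate $z$. So far the foliation $Z$ of $F'_z$ depends only measurably on $z$. Steps 1 to 3 show that it depends polynomially on $z$.

\textbf{Step 1}: \emph{Coordinates for the foliation.} The polynomials on $F'(x)$ that are constant along $Z$ form the graded algebra $\cA_x=\R[p]$. This family is invariant, hence parallel. So the corresponding algebra on $F'_z$ is generated by polynomials with leading terms $p$. We normalize them to equal $p$ on $\{y=0\}$. The leaves of $Z$ in $F'_z$ are then the level sets of a map
\[
\theta_z(p,y)=p+\sum_{\gamma\ne0}\tau_{\beta\gamma}(z)\,p^\beta y^\gamma ,
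\]
in each component of which the monomials of the sum have smaller weight than the leading term. Give each scalar coefficient $\tau$ the positive weight that makes $\theta$ homogeneous. We have $\tau(0)=0$. On $F'_z$ we can write $\pi=\Pi_{x,z}\circ\theta_z$, with $\Pi_{x,0}=\Pi_{\pi(x)}$. By the Lebesgue density theorem, for almost every $x$ the map
\begin{equation}\label{approx}
z\mapsto(\tau(z),\Pi_{x,z})\quad\text{is approximately continuous at }0 .
\end{equation}

A change of the coordinates $(z,p,y)$ transforms $(z,\tau)$ and $(z,\tau,\theta)$ by graded polynomial maps. Their coefficients are polynomials in those of the change and of its inverse. Let $\cS^\kappa_x$ be the space of functions of $z$ spanned by the monomials of weight $\kappa$ in $(z,\tau(z))$. It follows that $\cS^\kappa$ does not depend on the coordinates, and that it is a pure bundle of exponent $-\kappa$. Since their exponents differ, these spaces are linearly independent.

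\textbf{Step 2}: \emph{Comparison along a leaf of $Z$.} Let $x'$ be a typical point of $Z(x)$. Let $(z,p',y')$ be the homogeneous coordinates at $x'$ that correspond to $(z,p,y)$ under the holonomy. They differ from $(z,p,y)$ by terms of lower weight. Moreover $p'=p$ on $F'(x)$, because $p$ is homogeneous at $x'$ there. Let $\theta'_z$ be the map defined by these coordinates. Then $\theta_z=c_z\circ\theta'_z$, where $c_z(v)$ is the value of $\theta_z$ at the point with $p'=v$ and $y'=0$. We claim that
\begin{equation}\label{claim}
c_z=\id\quad\text{for almost every }z.
\end{equation}

Each component of $c_z(v)-v$ is a polynomial in $(z,\tau(z),v)$ whose terms have smaller weight than that component. It vanishes at $(z,\tau)=0$. Let $c_z^*$ be the action of $c_z$ on the elements of $\cA_x$ up to the largest weight of a generator. As a function of $z$,
\[
c^*-1\in\bigoplus_{0<\kappa<\kappa_1-\kappa_2}\cS^\kappa_x\otimes\Hom(\cA_x^{\kappa_1},\cA_x^{\kappa_2}).
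\]
Suppose this element is nonzero. Transport the first factor to $g^mx$ and the second to $g^nx$, and let $N(m,n)$ be the largest Lyapunov norm of a component. Increasing $m$ by one multiplies the norm of a component by $e^{-\kappa\pm\e}$. Increasing $n$ by one multiplies it by $e^{\kappa_1-\kappa_2\pm\e}$. Let $m(n)$ be the least $m\ge0$ with $N(m,n)\le1$. There are $c,C>0$, depending only on the weights, such that for large $n$
\[
(1+c)n\le m(n)\le Cn,\qquad N(m(n),n)\ge1/C,
\]
and $m(n)$ takes each large value at most $C$ times. Let $K$ be a Lusin set of measure sufficiently close to one. By Birkhoff's theorem there are arbitrarily large $n$ for which $g^nx$, $g^nx'$ and $g^mx$ all lie in $K$, where $m=m(n)$. We consider only such $n$.

Fix a ball in the $z$-space on which restriction of the functions in $\bigoplus\cS^\kappa$ is injective at all points of $K$. Let $B_m$ be the set of $z$ that $g^m$ takes into this ball. Let $\gamma_n$ express $g^n$ in the coordinates $p$. It is the same for $x$ and $x'$. By compactness of $K$ and the bounds on $N(m,n)$, for a fixed positive proportion of the $z\in B_m$ the map
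\[
h=\gamma_nc_z\gamma_n^{-1}
\]
lies in a fixed compact set of filtered automorphisms that does not contain the identity.

For all but a proportion $o(1)$ of the $z\in B_m$, the variables $z,\tau(z)$ of weight $\kappa$ have size at most $e^{-\kappa m+o(m)}$. To see this, apply \eqref{approx} at a visit to $K$ at a time $m-o(m)$ at which $B_m$ is still small. The same holds for the coefficients $\tau'$ of $\theta'$. Let $\theta^{(n)}$ be the map $\theta$ at $g^nx$, and write $\theta^{(n)}\circ g^n=R_n\circ\theta_z$ on $F'_z$. The automorphism $R_n$ depends polynomially on $(z,\tau)$ and equals $\gamma_n$ at $(z,\tau)=0$. In $R_n\gamma_n^{-1}$ a monomial of weight $\kappa$ in $(z,\tau)$ has coefficient at most $e^{\kappa n+o(n)}$. Since $m\ge(1+c)n$, we get $R_n\gamma_n^{-1}\to\id$. Likewise $R'_n\gamma_n^{-1}\to\id$ for $x'$.

Let $z_n$ and $z'_n$ be the coordinates of $g^nF'_z$ at $g^nx$ and $g^nx'$. They range over balls about $0$ whose radii tend to zero. Computing $\pi$ on $g^nF'_z$ in two ways gives
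\[
\Pi_{g^nx,z_n}\circ R_n\,c_z\,(R'_n)^{-1}=\Pi_{g^nx',z'_n}.
\]
Now $\pi(g^nx)=\pi(g^nx')$, and \eqref{approx} holds uniformly on $K$. Choose $z\in B_m$ with all the properties above and pass to a subsequence. In the limit $\Pi\circ h=\Pi$, where $\Pi$ is injective off a null set and $h\ne\id$. This contradiction proves \eqref{claim}.

\textbf{Step 3}: \emph{The foliation is polynomial.} By \eqref{claim}, $\theta_z=p'$ on $\{y'=0\}$ for almost every $x'\in Z(x)$. These are linear equations for $\tau(z)$ whose coefficients are polynomials in $z$. At $z=0$ they have only one solution. Indeed, in $F'(x)$ the sets $\{y'=0\}$ are graphs over the $p$-space through almost all points $(0,y)$. A polynomial that vanishes on all of them is zero, as one sees from its terms of lowest order in $p$. So finitely many of the equations determine $\tau(z)$ as a rational function that is regular at $0$.

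Thus $Z$ is smooth near $x$ in $F(x)$. By Lemma \ref{poly}(2) we can change the extension of $p$ from $F'(x)$ to $F(x)$ so that the leaves of $Z$ are the level sets of $(z,p)$. From now on $\pi=\Pi_{x,z}(p)$ on $F(x)$.

\textbf{Step 4}: \emph{The shear is bounded.} An element $b$ now acts by a graded map
\[
(z,p)\mapsto(A_bz,\Phi_b(z,p)),\qquad \Phi_b(0,p)=p ,
\]
with $A_b$ conformal, and
\begin{equation}\label{shear}
\Pi_{x,z}=\Pi_{bx,A_bz}\circ\Phi_b(z,\cdot).
\end{equation}
Let $K$ be a Lusin set and put $\rho_b=\min(1,\|A_b\|^{-1})$. We claim that the coefficients of $\Phi_b(\rho_bz,p)$ are bounded over all $x$ and $b$ with $x,bx\in K$. If not, there are sequences of such $x,b$, and radii $r=o(\rho_b)$, for which the polynomial $\Phi_b(rz,p)-p$ has norm one. Let $\Phi$ be a limit of $\Phi_b(rz,p)$. The maps $\Phi(z,\cdot)$ are unipotent automorphisms, and almost none of them is the identity. Both $rz$ and $A_brz$ tend to zero. So \eqref{approx} and \eqref{shear} give $\Pi=\Pi\circ\Phi(z,\cdot)$ for an essentially injective $\Pi$, which is impossible.

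\textbf{Step 5}: \emph{Conclusion.} The union of the ergodic components over which the layer has a $\Z^k$-invariant measurable norm is invariant under the flow. So it is null or conull.

Suppose it is null. Then for almost every $x\in K$ the infimum of $\|A_b\|$ over the $b$ with $bx\in K$ is zero, since otherwise this infimum would define an invariant norm. Take such elements with $A_b\to0$. By Step 4 we may assume $\Phi_b\to\Phi$. By \eqref{approx} and \eqref{shear}, $\Pi_{x,z}=\Pi_{\pi(x)}\circ\Phi(z,\cdot)$. So $\Phi(z,p)$ is the required coordinate on $F(x)$.

Suppose now that there is an invariant norm, and choose $z$ orthonormal for it. Put $w=(z,p)$ and $\tilde\Pi_x(w)=\Pi_{x,z}(p)$. By Step 4, returns to $K$ act on $w$ by a precompact family of graded automorphisms. If typical points $x,x'\in K$ lie in the same ergodic component, then $x'$ is a limit of points $bx\in K$. Hence $\tilde\Pi_x$ and $\tilde\Pi_{x'}$ differ by a graded automorphism. After a measurable graded change of $w$, we may therefore assume that $\tilde\Pi_x$ depends only on $\pi(x)$.

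Let $G_x$ be the group of filtered automorphisms of the $w$-space that preserve $\tilde\Pi_x$. It is a closed subgroup of a Lie group. If two typical points of $F(x)$ have the same value of $\pi$, the change between their coordinates $w$ belongs to $G_x$ and takes one to the other. So each level set of $\tilde\Pi_x$ lies in countably many orbits of the identity component of $G_x$. These orbits form a smooth foliation on a Zariski open set. Their preimages in $F(x)$ are invariant under the flow and under $\Z^k$. By Lemma \ref{poly}(2) they are locally the level sets of new homogeneous coordinates $p$. These are polynomials in $w$, and can be chosen to depend only on $\pi(x)$.

Near almost every point, $\pi$ is a function of the new $p$. Applying $g^{-n}$ shows that this holds on the whole leaf. The function is countable-to-one. So there is a countable measurable partition of $X$ such that, within a local leaf of $F$, the value of $\pi$ and the element of the partition determine $p$. By \eqref{asymp}, two typical points of a leaf lie in the same local leaf and in the same element at some negative time. So the function is injective, and the induction is complete.
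\end{proof}

If $\psi$ is a smooth cocycle on $M$, the theorem also holds for $(M\times\R)/\langle f\rangle$. Indeed, each ergodic component of this space has finitely many components above it in $X$. Choose one of them, and use the coordinates $p$ at a lift of $x$ to it. The resulting map $\Pi$ is finite-to-one, hence injective by the last paragraph of the proof.

\section{Rank one factors and rank one points}\label{factors}

\begin{proposition}\label{ergodic}
Suppose that the rank one points are not dense. Then for every admissible cocycle, $\pi$ is constant on almost every unstable leaf.
\end{proposition}

Throughout this section we assume that $\pi$ is not constant on unstable leaves, that is, $D^u=TZ^u$ is a proper subbundle of $E^u$. Using Proposition \ref{continuous}, we will show that every periodic point has rank one. Since periodic points are dense, this proves the proposition.

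\subsection{Two lemmas on the factor}

\begin{lemma}\label{free}
Suppose that a generic point $\eta\in Y$ and the point $g_t\eta$ have orbits that are asymptotic, forward or backward, along a set of density one. Then $t=0$. In particular, two typical points of a weak unstable leaf of $X$ with the same value of $\pi$ lie on the same leaf of $Z^u$.
\end{lemma}

\begin{proof}
Averaging $d(\cdot,g_t\cdot)$ along the orbit shows that $g_t$ is the identity almost everywhere on $Y$. If $t\ne0$, then $Y$ is a single periodic orbit. By \eqref{asymp}, the same argument then applies to the images of any two points of an unstable leaf. So $\pi$ is constant on the leaf, contrary to our assumption. The last assertion follows from \eqref{asymp} and Theorem \ref{fibers}.
\end{proof}

For a finite partition $P$ put $P^-=\bigvee_{j\ge1}g^jP$ and $P^n=\bigvee_{0\le j<n}g^{-j}P$. We regard partitions of $Y$ as partitions of $X$.

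\begin{lemma}\label{entropy}
Let $P$ be a finite partition of $X$ and let $\fB\subset P^-$ be a $\sigma$-algebra. Suppose that finite partitions $\xi_n$ satisfy
\[
H(\xi_n\mid P^n\vee\fB)=o(n)\quad\text{and}\quad H(\xi_n\mid P^-\vee\pi)=o(n).
\]
Then for each $\e>0$ there is a finite partition $Q$ of $Y$ with $H(\xi_n\mid Q^n\vee\fB)\le\e n$ for large $n$.
\end{lemma}

\begin{proof}
Let $h=H(P\mid P^-\vee\pi)$. Then $H(P^n\mid P^-\vee\pi)=nh$. By Pinsker's formula and martingale convergence, a fine enough $Q$ satisfies $H(P^n\mid Q^n)\le n(h+\e/2)$ for large $n$. So, conditionally on $Q^n\vee\fB$, the mutual information of $P^n$ and $P^-\vee\pi$ is at most $\e n/2$. By the first assumption, that of $\xi_n$ and $P^-\vee\pi$ is at most $\e n/2+o(n)$. By the second, it equals $H(\xi_n\mid Q^n\vee\fB)-o(n)$.
\end{proof}

\subsection{Smoothness of the fibers}

\begin{lemma}\label{bott}
The bundle $D^u$ is the pullback to $\Omega$ of a smooth subbundle on a finite cover of $M$ to which the action lifts. It is invariant under the holonomy of the stable foliation.
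\end{lemma}

\begin{proof}
The stable foliation is smooth by Proposition \ref{continuous}. We first show that its holonomy takes $D^u_x$ to $D^u_{x'}$, for almost every $x\in X$ and almost every $x'\in W^s(x)$.

Identify $X$ with a fundamental domain for $f$. Let $P$ record the Markov rectangles visited by the base point between $x$ and $gx$, both ends included. Let $\fB\subset P^-$ record the unstable Markov plaque in $M$. On each lift of a plaque to $\Omega$, fix one system of coordinates $p$, scaled to have $C^1$ norm at most one. Let $\xi_n$ record the value of $p$ to within $e^{-cn}$. For small $c$ we have $H(\xi_n\mid P^n\vee\fB)=O(1)$. By Lemma \ref{free}, also $H(\xi_n\mid P^-\vee\pi)=O(1)$. So Lemma \ref{entropy} applies.

Suppose that the assertion fails on a set of pairs of positive measure. After iterating forward, we may assume that $x$ and $x'$ lie over the same rectangle. Shrink the set so that the sheet of $x'$ is fixed and the law of $x'$ has density at most some $C$. Choose $(x,x')$ at random in this set. Let $\mathfrak C$ record the plaque of $Z^u$ through $x$ and the unstable Markov plaque of $x'$. It determines $\pi(x)$. By the stable version of \eqref{asymp}, the $Q^n$-names of $x$ and $x'$ differ in $o(n)$ places. Hence $H(Q^n(x')\mid\mathfrak C)=o(n)$. Passing to a measure of density at most $C$ increases conditional entropy by a factor of at most $C$. Therefore
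\[
H(\xi_n(x')\mid\mathfrak C)\le C\e n+o(n)\quad\text{for every }\e>0 .
\]
On the other hand, given $\mathfrak C$, the point $x$ has an absolutely continuous law on its plaque, and $p(x')$ is a smooth function of $x$ with nonzero derivative. So this entropy grows linearly, a contradiction.

Now take a typical pair of unstable plaques in a rectangle of $M$. Each carries finitely many foliations, coming from the sheets of $\Omega$. These are algebraic in the same normal coordinates, so distinct ones have distinct infinite jets at every point. The stable holonomy matches the two sets of tangent planes almost everywhere. Hence it matches the two sets of jets at density points, and so everywhere by continuity. By connectedness it locally takes each foliation to a single foliation. Spread these foliations from a typical plaque by the smooth stable holonomy. Their germs form the required finite cover.
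\end{proof}

We replace $M$ by this cover. It may be disconnected, but it is a factor of $\Omega$, so $f$ is ergodic on it and Proposition \ref{continuous} still applies. Define a smooth admissible cocycle by
\[
c(b,x)=\log\big|\det\big(Db|_{E^u_x/D^u_x}\big)\big| .
\]

\begin{lemma}\label{switch}
For the cocycle $c$, the ergodic component in $(M\times\R)/\langle f\rangle$ is not constant on unstable leaves.
\end{lemma}

\begin{proof}
The coordinates $p$ at $(x,t)$ define a density on $E^u_x/D^u_x$. Let $e^{\omega(x,t)}$ be its ratio to the Riemannian density. Since $b$ preserves $p$, we have $\omega(b(x,t))+c(b,x)=\omega(x,t)$. For $(x,t')\in\Omega\times\R$ define a measure on $Y$ by
\[
m_{x,t'}=\int_\R\mathbf 1_{[0,1]}\big(t'+\omega(x,t)\big)\,\delta_{\pi(x,t)}\,dt .
\]
It is invariant under the action defined by $c$. The set of triples $(x,t,t')$ that contribute has finite positive measure modulo $f$. So $m_{x,t'}$ is finite almost everywhere, and nonzero on a set of positive measure. Sum it over the fibers of $\Omega\to M$.

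If the lemma were false, this sum would be constant on unstable leaves. But $m_{x,t'}$ is carried by the flow orbit of $\pi(x,0)$. So $\pi$ would map a subset of positive measure of a typical unstable leaf of $X$ into one orbit. By \eqref{asymp} and Lemma \ref{free}, this subset would lie in one leaf of $Z^u$, which is impossible.
\end{proof}

From now on $X=(M\times\R)/\langle f\rangle$, and $\pi$, $D^u$ and $D^s$ refer to the cocycle $c$. Here $D^s=TZ^s$ comes from the stable version of Theorem \ref{fibers}, and may be all of $E^s$. The space $X$ is a closed manifold, and $g_t$ is a volume preserving Anosov flow. Its strong foliations are smooth, by Proposition \ref{continuous} applied to the endomorphisms of the equivariant bundle $T(M\times\R)/\R$. By the proof of Lemma \ref{bott}, $D^u$ and $D^s$ are smooth.

Let $x_1,x_2$ be typical points on a plaque of $Z^u$. Let $x_1',x_2'$ be their images in a nearby weak unstable leaf under strong stable holonomy. By Lemma \ref{bott}, $x_2'\in g_tZ^u(x'_1)$ for some $t$. The forward orbits of $\pi(x_1')$ and $\pi(x_2')$ are both asymptotic in density to that of $\pi(x_1)$. So $t=0$ by Lemma \ref{free}. Thus $E^s\oplus D^u$ is integrable in $X$, and similarly so is $D^s\oplus E^u$. Their intersection $D^s\oplus D^u$ is tangent to a smooth invariant foliation $Z$, and $\pi$ is constant on almost every leaf of $Z$.

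\subsection{Returns to a transversal}
Cover $X$ by finitely many foliation boxes for $Z$. The space of plaques of a box has smooth coordinates $(u,s,t)$ with the following properties. The flow is $\partial_t$. Weak stable leaves have constant $u$, weak unstable leaves have constant $s$, and strong stable leaves have constant $(u,t)$. In a box, $\pi$ is a function of $(u,s,t)$. The coordinates $p$ on an unstable plaque are functions of $u$, and those on a stable plaque are functions of $s$.

\begin{lemma}\label{returns}
There is a set $K$ of positive measure in a box such that $x$ and $bx$ lie on the same plaque of $Z$ whenever both belong to $K$.
\end{lemma}

The idea is that a nontrivial close return would make the ergodic components branch at a positive proportion of scales, which Lemma \ref{entropy} forbids.

\begin{proof}
\textbf{Step 1}: \emph{An entropy bound.} For a given box, let $\xi_j$ be the partition into the complement of the box and the dyadic cubes of side $2^{-j}$ in the coordinate $u$. Let $P$ be a partition of small diameter. Then $P^n$ determines $u$ to within $O(2^{-c_0n})$ for some $c_0>0$. An atom of $P^-$ lies in a weak unstable leaf. So by Lemma \ref{free}, $u$ takes only countably many values on an atom of $P^-\vee\pi$. Lemma \ref{entropy}, with trivial $\fB$, now gives
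\begin{equation}\label{zero}
H(\xi_j\mid\pi)=o(j).
\end{equation}
The same holds for the coordinate $s$.

\textbf{Step 2}: \emph{The map defined by a return.} Let $K$ be a piece of small diameter and positive measure of a Lusin set. Suppose that $x$ and $x'=bx$ lie in $K$. On a fixed ball $U$ of the $u$-space that contains $u(K)$, put $\gamma^u=p_{x'}^{-1}\circ p_x$. Define $\gamma^s$ in the same way. Both maps tend to the identity in $C^\infty$ as $d(x,x')\to0$.

Let $w\in W^u_{\rm loc}(x)$ have coordinate $u\in U$. Since $b$ preserves $p$, the point $bw$ lies on the same leaf of $Z^u$ as the points of $W^u_{\rm loc}(x')$ with coordinate $\gamma^u(u)$. This leaf is simply connected. Following $b$ by the holonomy of $Z$ along it gives a germ $\gamma$ of a diffeomorphism of the $(u,s,t)$-space. The germ preserves $\pi$, the flow and the foliations. So it has the form
\[
\gamma(u,s,t)=(\gamma^u(u),\,\gamma^s(s),\,t+\vartheta(u)),
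\]
with $\vartheta$ small. The germ in the variable $s$ does not depend on $w$, because $U$ is connected. We use $\gamma$ only as a germ along the weak unstable plaque of $x$.

Let $a$ be the larger of $\sup|\gamma^u-\id|$ and $\sup|\gamma^s-\id|$. If $a=0$, then $x$ and $x'$ have the same $(u,s)$, and by Lemma \ref{free} the same $t$. So it suffices to rule out arbitrarily close returns with $a>0$. Consider a sequence of such returns, and put $L=\log_2(1/a)$. By symmetry we may assume that $a$ is attained by $\gamma^u$. By interpolation, every $C^r$ norm of $\gamma^u-\id$ and of $\gamma^s-\id$ is at most $a^{1-o(1)}$. Hence we can choose $w$ as above with $|\gamma^u(u)-u|\ge a/2$, and with $u$ at distance $a^{o(1)}$ from $\partial U$.

\textbf{Step 3}: \emph{One return gives many scales.} We may take $s_0$ so large that $g$ expands $u$ by a factor of at least two between any two boxes. Follow the orbit of $w$ through boxes that contain it well inside, and put $\gamma_n=g^n\gamma g^{-n}$. From some time $n_0=o(L)$ on, $v_n=\gamma_n^u-\id$ is defined on a ball of fixed radius about $g^nw$. Let $A_n$ be its $C^r$ norm there. If $G$ expresses $g$ in the coordinate $u$, then
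\[
v_{n+1}=\big(G\circ(\id+v_n)-G\big)\circ G^{-1}.
\]
The $r$-th derivative of $v_n$ enters that of $v_{n+1}$ with a factor of at most $2^{-r}\|DG\|$. Fix $r$ large and interpolate the lower derivatives. As long as $A_n$ is small, we get
\begin{equation}\label{LY}
A_{n+1}\le\tfrac12A_n+C\sup|v_n| .
\end{equation}

Let $N$ bound the degree, in the coordinates $p$, of the polynomials on stable leaves up to the largest weight of a generator. Choose $c>0$ so small that for $n\le cL$ both $A_n$ and the $N$-jet of $\gamma_n^s-\id$ at $g^nw$ are at most $a^{1/2}$. The time shift of $\gamma_n$ then stays small too. We have $A_{n_0}\le a^{1-o(1)}$. The displacement at $g^nw$ at least doubles at each step, so $A_n\ge a^{1-c}/4$ at the end of this range.

So for each integer $j$ between $(1-2c/3)L$ and $(1-c/3)L$, there is $n\le cL$ with $A_n\le2^{-j}<A_{n+1}$. By \eqref{LY}, $\sup|v_n|\ge2^{-j}/2C$. Since $v_n$ is $O(2^{-j})$-Lipschitz, there is a ball $U_j$ of fixed radius on which
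\begin{equation}\label{scale}
2^{-j}/4C\le|v_n|\le2^{-j}.
\end{equation}

\textbf{Step 4}: \emph{Extension along stable leaves.} For almost every $u$, the polynomials in the stable coordinates $p$ form a filtered algebra $\cA(u)$ of smooth functions of $s$. Choose a Lusin set of values of $u$ in each box, so large that both $u$ and $\gamma_n^u(u)$ belong to it for half of the $u\in U_j$. This choice is independent of the return.

A typical point of the weak unstable plaque of $g^nw$ and its image under $\gamma_n$ have the same value of $\pi$. By Theorem \ref{fibers}, matching the stable coordinates $p$ at these two points gives a map between their stable leaves modulo $Z^s$ that preserves $\pi$. By injectivity of $\Pi$, this map extends the germ $\gamma_n^s$. It induces a filtered isomorphism $\cA(\gamma^u_n(u))\to\cA(u)$, which is determined by the $N$-jet of $\gamma_n^s$. This jet tends to that of the identity. So for $u$ as above, the extension is defined and $C^1$-close to the identity on a ball of fixed radius in the $s$-space.

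Together these extensions define an injective measurable map $\Theta_j$ on a subset of the box of measure at least some fixed $c_1>0$. It is a skew product over the action of $\gamma_n$ on $(u,t)$, so its Jacobian is bounded above and below. It preserves $\pi$, and it moves $u$ by the amount \eqref{scale}.

Fix a large integer $C_1$. For most $x$ in the domain of $\Theta_j$, the points $x$ and $\Theta_jx$ lie in the same atom of $\pi\vee\xi_{j-C_1}$ and in different atoms of $\xi_{j+C_1}$. So every prediction of $\xi_{j+C_1}$ from $\pi\vee\xi_{j-C_1}$ fails with probability bounded below, and
\[
H(\xi_{j+C_1}\mid\pi\vee\xi_{j-C_1})\ge c_2>0 .
\]
In one of the boxes this holds for a fixed positive proportion of the $j\le L$. Summing over $j$ and letting $a\to0$ contradicts \eqref{zero}.
\end{proof}

\subsection{Proof of Proposition \ref{ergodic}}
By Lemma \ref{returns}, an ergodic component that charges $K$ charges a single plaque there. By ergodicity of the flow, almost every component $\mu_\eta$ charges a plaque. It is then carried by countably many leaves of $Z$. As $\pi$ is constant along $Z$, we have $\mu_\eta=\rho\,\mathrm{vol}_Z$ on these leaves, where $\rho$ is a positive measurable function on $X$. The flow permutes the probability measures $\mu_\eta$, so
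\[
\rho(g_tx)\,|\det(Dg_t|_{T_xZ})|=\rho(x).
\]
Liv\v sic's theorem \cite{Li} says that a measurable solution of a H\"older cohomological equation over a volume preserving Anosov flow agrees almost everywhere with a continuous one. So $\rho$ is bounded below. Hence each $\mu_\eta$ charges only a bounded number of plaques in each box. In particular, almost every $\Z^k$-orbit in $M\times\R$ meets a bounded number of plaques in any given small box.

Let $q\in M$ be periodic. Let $b_1,\dots,b_m$ be elements of its stabilizer with $|c(b_i,q)|\le1$ that act differently on $T_qM/(E^s\oplus D^u)$. There is a nonempty open set of $x$ near $q$ for which the points $b_ix$ lie on distinct local leaves of $E^s\oplus D^u$. For small $t$ the points $b_i(x,t)$ then lie on distinct plaques of $Z$ near $\{q\}\times[-2,2]$. So $m$ is bounded.

The set of $b$ in the stabilizer with $|c(b,q)|\le1$ contains at least a constant times $R^{k-1}$ elements of norm at most $R$. We have shown that it has finite image in $GL(E^u_q/D^u_q)$. So a subgroup of rank $k-1$ acts trivially on $E^u_q/D^u_q\ne0$, and $q$ is a rank one point. \qed

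\section{Regularity and the proof of Theorem \ref{main}}\label{proof}

\begin{proof}[Proof of Theorem \ref{regular}]
Let $\sigma$ be a measurable invariant section. We show by induction on $l$ that on almost every leaf of $F_l$ it agrees almost everywhere with a smooth section. Assume this for $F_{l-1}$, and consider the space $\cT_x$ of \eqref{template} on the layer $F_l(x)/F_{l-1}$.

Use the cocycle $\psi_l$. A point $(x,t)$ makes the layer a Euclidean space with origin $x$. So $\cT_x$ defines a finite-dimensional space of measurable functions on a standard Euclidean space, up to rotation. The rotation group is compact, so this is a measurable map to a countably separated space. It is $\Z^k$-invariant, hence a function of $\pi$. By Proposition \ref{ergodic} it is constant on almost every unstable leaf.

Thus for almost every pair of points of the layer there is an isometry that takes one to the other and preserves $\cT_x$. The isometries that preserve $\cT_x$ form a closed group $G$. It has a conull orbit, so it is transitive. Its representation on $\cT_x$ is continuous, hence smooth. For $\tau\in\cT_x$ and a typical $z$, the function $h\mapsto\tau(hz)$ on $G$ agrees almost everywhere with a matrix coefficient. So the functions in $\cT_x$ are smooth, which completes the induction.

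The same argument applies to $f^{-1}$. Proposition \ref{boot} now shows that $\sigma$ is smooth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In any equivariant bundle the Oseledets projections of $f$ are $\Z^k$-invariant, hence smooth by Theorem \ref{regular}. In particular each $E_\lambda$ is an equivariant bundle. So is its bundle of $1$-jets of sections, which fits in the exact sequence
\[
0\to T^*M\otimes E_\lambda\to J^1E_\lambda\to E_\lambda\to0 .
\]
The exponents of the kernel have the form $\lambda-\lambda'$ with $\lambda'\ne0$. So the Oseledets bundle of $J^1E_\lambda$ with exponent $\lambda$ is a smooth invariant complement to the kernel. Such a complement is an invariant connection on $E_\lambda$. The sum of these connections is a smooth invariant connection on $M$.

Benoist and Labourie \cite{BL} proved that a topologically transitive Anosov diffeomorphism with $C^\infty$ stable and unstable distributions that preserves a $C^\infty$ connection is $C^\infty$-conjugate to a hyperbolic affine automorphism of an infranilmanifold. This applies to $f$. Every $b$ lifts to the canonical nilmanifold cover, and there commutes with a power of a lift of $f$. A homeomorphism of a nilmanifold that commutes with a hyperbolic affine map is affine \cite{W}. So the whole action is affine.
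\end{proof}

\begin{proof}[Proof of Corollaries \ref{finite} and \ref{berend}]
Suppose there is a rank one point. By Lemma \ref{curve}, a subgroup of rank $k-1$ fixes a curve pointwise. This subgroup meets every $\Z^2$ subgroup nontrivially, which contradicts the hypothesis of Corollary \ref{finite}. For a faithful action its fixed set is a proper closed invariant set, which contradicts the hypothesis of Corollary \ref{berend}. So in both cases Theorem \ref{main} applies.
\end{proof}

\section{Sections that are smooth along almost every leaf}\label{uniform}

The following result concerns a single diffeomorphism and does not depend on the preceding sections. It requires no uniformity of the leafwise derivatives and no bunching.

\begin{proposition}\label{boot}
Let $f$ be a volume preserving $C^\infty$ Anosov diffeomorphism with a smooth linear lift to a vector bundle. Let $\sigma$ be a measurable invariant section. Suppose that on almost every stable leaf, and on almost every unstable leaf, $\sigma$ agrees almost everywhere with a smooth section. Then $\sigma$ agrees almost everywhere with a smooth section over $M$.
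\end{proposition}

\begin{proof}
Let $\|\sigma\|_{r,x}$ refer to the smooth version of $\sigma$ on the unit ball of $W^u(x)$. Since $f^{-1}$ contracts unstable leaves, differentiating $\sigma=f_*\sigma$ gives, for all large $r$,
\[
\|\sigma\|_{r,fx}\le\tfrac14\|\sigma\|_{r,x}+C_r\|\sigma\|_{r-1,x}.
\]
By interpolation there are $\delta,C>0$ such that, for every $\delta$-dense subset $\Lambda$ of the unit ball,
\[
C_r\|\sigma\|_{r-1,x}\le\tfrac14\|\sigma\|_{r,x}+C\sup\nolimits_\Lambda|\sigma| .
\]
Choose finitely many compact pieces of typical stable leaves whose union meets every unstable unit ball in a $\delta$-dense set. The stable version of $\sigma$ is bounded on these pieces. By absolute continuity, for almost every unstable leaf the two versions agree at the points of intersection. Hence
\[
\|\sigma\|_{r,fx}\le\tfrac12\|\sigma\|_{r,x}+C'\quad\text{for almost every }x .
\]
Iterate this from backward returns to a set on which $\|\sigma\|_{r,x}$ is bounded. We get $\|\sigma\|_{r,x}\le2C'$ almost everywhere. The same bounds hold along stable leaves.

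In particular $\sigma$ is uniformly Lipschitz along almost every leaf of both foliations. By local product structure and absolute continuity, it agrees almost everywhere with a Lipschitz section. Typical leaves are dense, so the bounds pass to all leaves. Journ\'e's theorem \cite{J} says that a function that is uniformly $C^\infty$ along two transverse continuous foliations with uniformly smooth leaves is $C^\infty$. This completes the proof.
\end{proof}

\begin{thebibliography}{BEFR}

\bibitem[AV]{AV} A. Avila and M. Viana, \emph{Extremal Lyapunov exponents: an invariance principle and applications}, Invent. Math. 181 (2010).

\bibitem[BL]{BL} Y. Benoist and F. Labourie, \emph{Sur les diff\'eomorphismes d'Anosov affines \`a feuilletages stable et instable diff\'erentiables}, Invent. Math. 111 (1993), 285--308.

\bibitem[BQ]{BQ} Y. Benoist and J.-F. Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. 174 (2011).

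\bibitem[Be]{Be} D. Berend, \emph{Multi-invariant sets on tori}, Trans. Amer. Math. Soc. 280 (1983).

\bibitem[BEFR]{BEFR} A. Brown, A. Eskin, S. Filip and F. Rodriguez Hertz, \emph{Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method}, arXiv:2502.14042.

\bibitem[DSVX]{DSVX} D. Damjanovi\'c, R. Spatzier, K. Vinhage and D. Xu, \emph{The Zimmer program for partially hyperbolic actions}, arXiv:2211.08195.

\bibitem[DX]{DX} D. Damjanovi\'c and D. Xu, \emph{On classification of higher rank Anosov actions on compact manifold}, arXiv:1801.04904.

\bibitem[DZ]{DZ} D. Damjanovi\'c and J. Zhang, \emph{On the stability of rank-one factors for Anosov $\Z^k$-actions}, arXiv:2610.33228.

\bibitem[EM]{EM} A. Eskin and M. Mirzakhani, \emph{Invariant and stationary measures for the $SL(2,\R)$ action on moduli space}, Publ. Math. IH\'ES 127 (2018).

\bibitem[FKS]{FKS} D. Fisher, B. Kalinin and R. Spatzier, \emph{Global rigidity of higher rank Anosov actions on tori and nilmanifolds}, with an appendix by J. F. Davis, J. Amer. Math. Soc. 26 (2013).

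\bibitem[GS]{GS} E. Goetze and R. Spatzier, \emph{Smooth classification of Cartan actions of higher rank semisimple Lie groups and their lattices}, Ann. of Math. 150 (1999).

\bibitem[GK]{GK} M. Guysinsky and A. Katok, \emph{Normal forms and invariant geometric structures for dynamical systems with invariant contracting foliations}, Math. Res. Lett. 5 (1998).

\bibitem[J]{J} J.-L. Journ\'e, \emph{A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana 4 (1988).

\bibitem[K]{K} B. Kalinin, \emph{Liv\v sic theorem for matrix cocycles}, Ann. of Math. 173 (2011).

\bibitem[KKR]{KKR} B. Kalinin, A. Katok and F. Rodriguez Hertz, \emph{Nonuniform measure rigidity}, Ann. of Math. 174 (2011).

\bibitem[KSa1]{KSa1} B. Kalinin and V. Sadovskaya, \emph{On the classification of resonance-free Anosov $\Z^k$ actions}, Michigan Math. J. 55 (2007).

\bibitem[KSa2]{KSa2} B. Kalinin and V. Sadovskaya, \emph{Normal forms for non-uniform contractions}, J. Mod. Dyn. 11 (2017).

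\bibitem[KSp]{KSp} B. Kalinin and R. Spatzier, \emph{On the classification of Cartan actions}, Geom. Funct. Anal. 17 (2007).

\bibitem[KR]{KR} A. Katok and F. Rodriguez Hertz, \emph{Arithmeticity and topology of smooth actions of higher rank abelian groups}, J. Mod. Dyn. 10 (2016).

\bibitem[KS]{KS} A. Katok and R. Spatzier, \emph{Invariant measures for higher-rank hyperbolic abelian actions}, Ergodic Theory Dynam. Systems 16 (1996).

\bibitem[Le]{Le} F. Ledrappier, \emph{Positivity of the exponent for stationary sequences of matrices}, in: Lyapunov exponents, Lecture Notes in Math. 1186, Springer, 1986.

\bibitem[LM]{LM} H. Lee and A. Maldonado, \emph{On the classification of volume-preserving Anosov actions by higher-rank lattices}, arXiv:2611.36597.

\bibitem[Li]{Li} A. N. Liv\v sic, \emph{Cohomology of dynamical systems}, Math. USSR Izv. 6 (1972).

\bibitem[Me]{Me} K. Melnick, \emph{Non-stationary smooth geometric structures for contracting measurable cocycles}, Ergodic Theory Dynam. Systems 39 (2019).

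\bibitem[Ra]{Ra} M. Ratner, \emph{Horocycle flows, joinings and rigidity of products}, Ann. of Math. 118 (1983).

\bibitem[RW]{RW} F. Rodriguez Hertz and Z. Wang, \emph{Global rigidity of higher rank abelian Anosov algebraic actions}, Invent. Math. 198 (2014).

\bibitem[SV]{SV} R. Spatzier and K. Vinhage, \emph{Cartan actions of higher rank abelian groups and their classification}, J. Amer. Math. Soc. 37 (2024).

\bibitem[TZ]{TZ} M. Tsujii and Z. Zhang, \emph{Smooth mixing Anosov flows in dimension three are exponentially mixing}, Ann. of Math. 197 (2023).

\bibitem[W]{W} P. Walters, \emph{Conjugacy properties of affine transformations of nilmanifolds}, Math. Systems Theory 4 (1970).

\bibitem[Z]{Z} R. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
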